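\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\allowdisplaybreaks
\begin{document}
\title[Lattice points in sets of infinite measure]{Irregularities of distribution and lattice points in sets of infinite measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every measurable set of infinite measure in $\R^d$, $d\geq2$, can be moved rigidly so as to cover infinitely many integer points.
\end{abstract}
\maketitle

\section{Introduction}

In 1914 Blichfeldt \cite{Bl} asked how many lattice points an arbitrary set can be made to cover. An average over translations gives the following answer.

\begin{theorem}[Blichfeldt]
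Let $k$ be a positive integer and let $E\subset\R^d$ have Lebesgue measure greater than $k$. Then some translate of $E$ contains at least $k+1$ points of $\Z^d$.
\end{theorem}

A set of infinite measure therefore covers as many integer points as we please. However, the position depends on the number, and it may happen that no translate covers infinitely many. Once rotations are allowed, two questions arise.

\begin{itemize}
\item Can every measurable set of infinite measure be placed so that it covers infinitely many integer points?
\item For a given $k\geq1$, can a measurable planar set cover exactly $k$ integer points in every position?
\end{itemize}

Both belong to the family of lattice point problems of Steinhaus, see \cite{Sie,Croft} and \cite[Chapter E]{CFG}. For the first one the attribution is quoted from memory, and we know of no earlier answer.

Our main purpose is to answer the first question affirmatively in every dimension $d\geq2$. The estimate behind the proof also answers the second one negatively for every $k$, even when the rotations are confined to an arbitrarily short arc.

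\medskip

We treat these as problems on irregularities of distribution. We turn the lattice about a distant point, and compare the mean number of its points in a bounded set $\Omega$ with the measure of $\Omega$. The starting idea is taken from Brandolini, Colzani and Travaglini \cite[Section 4]{BCT}: after averaging over rotations, the discrepancy of a Borel set is governed by the mass of $\widehat\chi_\Omega$ in annuli, and this mass is governed by the symmetric differences $(h+\Omega)\bigtriangleup\Omega$. In \cite{BCT} the point set is handled through the positive kernel of Cassels and Montgomery. Here positivity is used to replace the lattice with a sieve majorant.

Other ingredients are borrowed as well. Splitting a set into a smooth part and a small rough part, in order to find distances in it, is Bourgain's method \cite{Bou}. Expanding the spheres of radius $\sqrt m$ into the functions $e^{2\pi i\tau|x|^2}$ goes back to Kolountzakis and Wolff \cite{KW}. The majorant combines the enveloping sieve \cite{RR,GT} with a device of Erd\H{o}s \cite{Erd}. A related majorant was constructed by Matthiesen \cite{Mat}.

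\section{Notation and Main Results}

We write $|F|$ for Lebesgue measure, $B_R$ for the open ball of radius $R$ about the origin, $e(t)=e^{2\pi it}$, and $\widehat f(\xi)=\int f(x)e(-\xi\cdot x)\,dx$. The Haar measure $d\sigma$ on $SO(d)$ has mass one. The positive constants $C,c$ may change from line to line.

It is convenient to move the lattice rather than the set. A \emph{position} is a pair $(x,\sigma)\in\R^d\times SO(d)$, and
\[
\mathcal N_E(x,\sigma)=\operatorname{card}\big(E\cap(x+\sigma\Z^d)\big).
\]

\subsection{Sets of infinite measure}

\begin{theorem}\label{T1}
Let $d\geq2$ and let $E\subset\R^d$ be measurable, with $|E|=+\infty$. Then the positions such that $\mathcal N_E(x,\sigma)=+\infty$ are dense in $\R^d\times SO(d)$. More generally, given countably many sets of infinite measure, there is a dense set of positions in which the lattice has infinitely many points in each of them.
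\end{theorem}

Section \ref{S:sharp} shows that the hypothesis is sharp.

\begin{corollary}
Every measurable set of infinite measure in $\R^d$, $d\geq2$, contains an infinite subset in which all the squared distances are integers.
\end{corollary}

If all linear images of $\Z^d$ are allowed, then almost every lattice has infinitely many points in $E$, by a theorem of Schmidt \cite{Sch}. That theorem gives no information on the rotated copies of $\Z^d$, which form a null family. For open sets Theorem \ref{T1} follows from Baire's theorem. The difficulty lies in sets without interior.

\begin{remark}
We do not prove that $\mathcal N_E=+\infty$ in almost every position, and we do not treat arbitrary lattices.
\end{remark}

\subsection{Examples}

Neither translations nor rotations suffice on their own.

\begin{example}
The set $\bigcup_{j\geq1}(j,j+1/j)\times(0,1)^{d-1}$ has infinite measure, and it meets every translate of $\Z^d$ in a finite set. In particular Theorem \ref{T1} is false for $d=1$.
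\end{example}

\begin{example}
The set $\{y:|y|^2\notin\Z\}$ has full measure, and it misses $\sigma\Z^d$ for every $\sigma$.
\end{example}

\subsection{Discrepancy for a lattice through a distant point}

Let $\Omega_1,\ldots,\Omega_J\subset\R^d$ be bounded Borel sets, let $n_1,\ldots,n_J\in\Z^d$, and let $\gamma:SO(d)\to[0,1]$ be smooth. Put
\begin{equation}\label{Phi}
\Phi(x,\sigma)=\gamma(\sigma)\prod_{j=1}^J\chi_{\Omega_j}(x+\sigma n_j).
\end{equation}
We compare the integral of $\Phi$ with its mean over the lattices through a point $y$:
\[
\mathcal M\Phi(y)=\int_{SO(d)}\sum_{n\in\Z^d}\Phi(y+\sigma n,\sigma)\,d\sigma,
\qquad
\mathcal D(y)=\mathcal M\Phi(y)-\iint\Phi\,dx\,d\sigma .
\]
The regularity of the sets is measured by
\[
\omega(t)=\max_j\,\sup_{|h|\leq t}\,\big|(h+\Omega_j)\bigtriangleup\Omega_j\big| .
\]

\begin{theorem}\label{T2}
Let $d\geq2$ and $\varepsilon>0$. Then the set $\{y:|\mathcal D(y)|>\varepsilon\}$ has finite measure. If $d=2$, there exist $C,c>0$, depending on $\Phi$ and $\varepsilon$, such that for every $L\geq1$
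\begin{equation}\label{main}
\big|\{y:|y|\geq L,\ |\mathcal D(y)|>\varepsilon\}\big|\leq C\,\omega(L^{-0.98})^{5/2}+CL^{-c}.
\end{equation}
\end{theorem}

The first assertion requires no regularity of the sets $\Omega_j$, and it is all that Theorem \ref{T1} needs. The exponent $5/2$ is used for the next result.

\subsection{Sets of finite measure}

\begin{theorem}\label{T3}
Let $E\subset\R^2$ be measurable, with $0<|E|<+\infty$. Then the rotations $\sigma$ such that $x\mapsto\mathcal N_E(x,\sigma)$ is almost everywhere constant form a closed nowhere dense subset of $SO(2)$.
\end{theorem}

\begin{corollary}
Let $k\geq1$ and let $I\subset SO(2)$ be an arc. No measurable set satisfies $\mathcal N_E(x,\sigma)=k$ for almost every $(x,\sigma)\in\R^2\times I$.
\end{corollary}

The literature concentrates on the case $k=1$, $I=SO(2)$. Without measurability such a set exists, by Jackson and Mauldin \cite{JM}. Croft \cite{Croft} and Beck \cite{Beck} excluded bounded measurable sets. Kolountzakis and Wolff \cite{KW} showed that a measurable example must satisfy $\int_E|x|^\alpha dx=+\infty$ for every $\alpha>46/27$. They also excluded measurable examples in dimension $d\geq3$, see also \cite{KP}. For a recent account see \cite{Lai}. The point of Theorem \ref{T3} is that both the multiplicity and the arc are arbitrary.

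\section{Sets that cover few points}\label{S:sharp}

The condition $|E|=+\infty$ cannot be replaced by the divergence of a weighted integral.

\begin{theorem}
Let $\Psi\geq0$ be a measurable function on $\R^d$ with $\Psi(x)\to+\infty$ as $|x|\to+\infty$. There is a Borel set $E$ such that $\int_E\Psi=+\infty$ and $\mathcal N_E\leq1$ in every position.
\end{theorem}

\begin{proof}
By the Riemann--Lebesgue lemma, as $|y_0|\to+\infty$ the function $|x-y_0|^2$ becomes uniformly distributed modulo $1$ on any fixed ball. Let $F_1=B_{1/4}$, and suppose that $F_1,\ldots,F_j$ have positive measure and lie in $B_R$, with $R\geq1$. Choose $0<\eta<1/6$ such that $7\eta|B_R|\leq2^{-j-1}\min_{i\leq j}|F_i|$, and set
\begin{align*}
F_{j+1}&=\{y:|y-y_0|<\eta/R,\ \operatorname{dist}(|y|^2-|y_0|^2,\Z)\leq\eta\},\\
H_{j+1}&=\{x\in B_R:\operatorname{dist}(|x-y_0|^2,\Z)\leq3\eta\}.
\end{align*}
Their measures tend to $2\eta|B_{\eta/R}|$ and $6\eta|B_R|$ as $|y_0|\to+\infty$. Fix $y_0$ so far away that $|y_0|>R+1$, $|H_{j+1}|\leq7\eta|B_R|$, and $\Psi\geq|F_{j+1}|^{-1}$ on $F_{j+1}$. If $x\in B_R\setminus H_{j+1}$ and $y\in F_{j+1}$, then
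\[
|x-y|^2=|x-y_0|^2+(|y|^2-|y_0|^2)-2x\cdot(y-y_0)
\]
is not an integer. Every $F_j$ has diameter less than $1$. Hence no two distinct points of $E=\bigcup_i\big(F_i\setminus\bigcup_{j>i}H_j\big)$ have integer squared distance. Since $E$ retains at least half of each $F_i$, we have $\int_E\Psi=+\infty$.
\end{proof}

\section{Proof of Theorem \ref{T2}}

Let $r_d(m)$ be the number of $n\in\Z^d$ with $|n|^2=m$, and let $\mu_\rho$ be the uniform probability measure on the sphere of radius $\rho$. Define
\[
Tw(y)=\int_{SO(d)}\sum_{n\neq0}w(y+\sigma n)\,d\sigma=\sum_{m\geq1}r_d(m)\,\mu_{\sqrt m}*w(y).
\]
We must show that, when $w$ has small integral, $Tw$ is small outside a set of finite measure. The first lemma is a form of the upper estimate in \cite[Section 4]{BCT}.

\begin{lemma}\label{L:mod}
For $w\in L^2(\R^2)$ let $\omega_w(t)=\sup_{|h|\leq t}\|w(\cdot-h)-w\|_2^2$. Then
\[
\int_{|\xi|\geq M}|\widehat w(\xi)|^2d\xi\leq C\,\omega_w(1/M).
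\]
\end{lemma}

\begin{proof}
We have $\|w(\cdot-h)-w\|_2^2=\int|1-e(h\cdot\xi)|^2|\widehat w(\xi)|^2d\xi$. The mean of $|1-e(h\cdot\xi)|^2$ over $|h|\leq1/M$ is a continuous function of $|\xi|/M$, positive on $[1,+\infty)$, with limit $2$.
\end{proof}

Fix a smooth function $0\leq\psi\leq1$, supported in $(1/4,16)$ and equal to $1$ on $[1/2,8]$.

\begin{lemma}\label{L:comb}
For every $\eta>0$ there exist $C_\eta,c_\eta>0$ with the following property. If $L\geq1$, $K\geq L^\eta$ and $\alpha\in\R$, then the measure on $\R^2$
\[
\pi\sum_m\psi(m/L^2)e(\alpha m)\,\mu_{\sqrt m}-\sum_{\tau\in\alpha+\Z,\ |\tau|\leq K}\psi(|z|^2/L^2)\,e(\tau|z|^2)\,dz
\]
has Fourier transform bounded by $C_\eta K^{-c_\eta}$.
\end{lemma}

\begin{proof}
Let $\Gamma(z)=\psi(|z|^2)$ and $k_\tau(z)=\Gamma(z/L)e(\tau|z|^2)$. By the Poisson formula for $\lambda\mapsto\psi(\lambda/L^2)\widehat\mu_{\sqrt\lambda}(\xi)$, the transform in question is $\sum\widehat k_\tau(\xi)$, summed over $\tau\in\alpha+\Z$ with $|\tau|>K$. The transform of $e(\tau|z|^2)$ is $\frac{i}{2\tau}e(-|\xi|^2/4\tau)$. Hence
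\begin{align*}
\widehat k_\tau(\xi)&=\frac i{2\tau}\int\widehat\Gamma(u)\,e\Big(-\frac{|\xi-u/L|^2}{4\tau}\Big)du\\
&=\frac i{2\tau}\,e\Big(-\frac{|\xi|^2}{4\tau}\Big)\Gamma\Big(\frac{\xi}{2\tau L}\Big)+O(\tau^{-2}L^{-2}).
\end{align*}
The errors add up to $O(1/K)$. The main terms vanish unless $N<|\tau|<8N$, where $N=|\xi|/(8L)$, so their sum is bounded. We may therefore assume $K\geq64$ and $N\geq K/8\geq K^{1/2}$. Then $L\leq N^{2/\eta}$.

We use van der Corput's test \cite[Theorems 5.9 and 5.13]{Tit}. If $j\geq2$, $P=2^{j-1}$, and a real phase has $j$-th derivative comparable to $\lambda$ on an interval of length $O(N)$, then its exponential sum over that interval is
\[
O\big(N\lambda^{1/(2P-2)}+N^{1-2/P}\lambda^{-1/(2P-2)}\big).
\]
For the phase $16N^2L^2/\tau$ we have $\lambda=L^2N^{1-j}$. Take the least $j\geq2$ such that $\lambda\leq N^{-1/2}$. Then $\lambda\geq N^{-3/2}$ and $j\leq3+4/\eta$, and the bound is $O(N^{1-1/(4P)})$. By partial summation the main terms add up to $O(N^{-1/(4P)})$.
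\end{proof}

The next lemma is the core of the argument. Fix $R\geq1$ and a smooth function $0\leq\zeta\leq1$, supported in $B_{R+1}\subset\R^2$ and equal to $1$ on $B_R$. For a Borel set $Y\subset\{L\leq|y|<2L\}$ of measure $\beta>0$ let
\[
g_\tau(x)=\int_Ye(\tau|x-y|^2)\,dy .
\]

\begin{lemma}\label{L:block}
Let $1\leq Q\leq L^{1/100}$ and $(4Q)^{-1}\leq K\leq L^{1/100}$. Let $\mathcal A$ be the set of rationals in $[K,2K)$ whose reduced denominator lies in $[Q,2Q)$, and let $F=\zeta\sum_{\tau\in\mathcal A}c_\tau g_\tau$, with $|c_\tau|\leq1$. For $L$ large, and with $C$ depending only on $\zeta$:

1) $\displaystyle\int_{|\xi|\notin[KL,16KL]}|\widehat F(\xi)|^2d\xi\leq CL^{-2}\beta$;

2) $\|F\|_2\leq C\,Q^{0.72}K^{-0.04}\beta^{4/5}$.
\end{lemma}

\begin{proof}
Note that $\operatorname{card}\mathcal A\leq8KQ^2$ and $\beta\leq CL^2$. For $|t|\leq2K$ and every $N$, integration by parts shows that the Fourier transforms of $\zeta(x)e(t|x|^2)$ and $\zeta(x)^2e(t|x|^2)$ are bounded by
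\begin{equation}\label{decay}
C_N\big(1+|\xi|/(1+K)\big)^{-N}.
\end{equation}

1) Let $\zeta_\tau(x)=\zeta(x)e(\tau|x|^2)$. Then $\widehat{\zeta g_\tau}(\xi)=\int_Ye(\tau|y|^2)\,\widehat{\zeta_\tau}(\xi+2\tau y)\,dy$. Since $2KL\leq|2\tau y|\leq8KL$, for $|\xi|\notin[KL,16KL]$ we have $|\xi+2\tau y|\geq(|\xi|+KL)/4$. Also $KL/(1+K)\geq L^{0.99}/8$. Now apply (\ref{decay}) with $N$ large.

2) We first prove that
\begin{equation}\label{bessel}
\Sigma:=\sum_{\tau\in\mathcal A}\|\zeta g_\tau\|_2^2\leq CK^{-2}\beta .
\end{equation}
Let $f_\tau=\zeta^2\overline{g_\tau}$ and $V_\tau(y)=\int f_\tau(x)e(\tau|x-y|^2)\,dx$. Then $\Sigma=\int_Y\sum V_\tau$, so that
\[
\Sigma^2\leq\beta\int\psi(|y|^2/L^2)\Big|\sum_\tau V_\tau(y)\Big|^2dy .
\]
By Plancherel's theorem $\|V_\tau\|_2=\|f_\tau\|_2/(2\tau)$, so the diagonal terms of the integral contribute at most $K^{-2}\Sigma$. A term with $\tau\neq\tau'$ is the integral of $f_\tau(x)\overline{f_{\tau'}(x')}$ against
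\[
\int\psi(|y|^2/L^2)\,e\big(\tau|x-y|^2-\tau'|x'-y|^2\big)\,dy .
\]
Here $|\tau-\tau'|\geq L^{-0.02}/4$ and $|\tau x-\tau'x'|\leq CL^{0.01}$. With $y=Lz$ the phase becomes, up to an additive constant, $(\tau-\tau')L^2(|z|^2+u\cdot z)$, where $|u|\leq CL^{-0.97}$. It has no critical point in $1/2\leq|z|\leq4$, so the last integral is $O(L^{-N})$ for every $N$. Thus the off-diagonal terms contribute $O(L^{-1}\Sigma)$, and (\ref{bessel}) follows. By the Cauchy--Schwarz inequality,
\begin{equation}\label{first}
\|F\|_2^2\leq CQ^2K^{-1}\beta .
\end{equation}

For a second bound, expand
\[
\|F\|_2^2=\sum_{\tau,\tau'}c_\tau\overline{c_{\tau'}}\,\langle\zeta g_\tau,\zeta g_{\tau'}\rangle
\]
and group the pairs according to the reduced fraction $\tau'/\tau=b/a$. We have $a/2<b<2a$ and $a\leq8KQ^2$. Let $H=KQ^{2/3}\beta^{1/3}$. There are at most $2H^2$ fractions with $a\leq H$, and each contributes at most $\Sigma$. Together they give at most $CQ^{4/3}\beta^{5/3}$.

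The pairs with $a>H$ contribute at most $\int_Y\int_Y\sum|I_{\tau,\tau'}(y,y')|\,dy\,dy'$, where
\[
I_{\tau,\tau'}(y,y')=\int\zeta(x)^2e\big(\tau|x-y|^2-\tau'|x-y'|^2\big)\,dx .
\]
By (\ref{decay}) this integral is bounded, and it is $O(L^{-N})$ unless $|\tau y-\tau'y'|\leq L^{0.1}$. In the latter case
\[
\Big|\frac ba-\frac{|y|}{|y'|}\Big|\leq4L^{-0.89}.
\]
Distinct fractions $b/a$ differ by at least $L^{-0.06}/64$. Hence, for given $y$ and $y'$, \emph{at most one fraction} $b/a$ gives terms that are not negligible.

We count the pairs belonging to one fraction. Let $\tau=n/q$ be reduced, $a_1=\gcd(a,n)$ and $b_1=\gcd(b,q)$. The reduced denominator of $\tau'=bn/(aq)$ is $aq/(a_1b_1)$. It is less than $2Q$, so $a_1b_1>a/2$. Since $n<4KQ$ and $q<2Q$, each choice of divisors $a_1\mid a$ and $b_1\mid b$ allows at most $8KQ^2/(a_1b_1)\leq16KQ^2/a$ values of $\tau$. By the divisor bound, a fraction with $a>H$ has at most $C(KQ^2)^{1/50}KQ^2/H$ pairs. Therefore
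\begin{equation}\label{second}
\|F\|_2^2\leq C(KQ^2)^{1/50}Q^{4/3}\beta^{5/3}.
\end{equation}
The negligible terms $O(L^{-N}\beta^2)$ have been absorbed, because $KQ^2\geq1/4$ and $\beta\leq CL^2$. The geometric mean of (\ref{first}) and (\ref{second}), with weights $1/10$ and $9/10$, gives 2).
\end{proof}

The arithmetic input is the following. It is proved in the Appendix.

\begin{lemma}\label{L:sieve}
Let $\eta>0$ and $0<\kappa\leq1/100$. There is a constant $A$ such that, for $L$ large, the following statements hold. In both, $I$ ranges over the intervals in $[1,16L^2]$ of length $|I|\geq L$.

1) There is a function $\nu:\Z\to[0,+\infty)$ of the form
\[
\nu(m)=\sum_{q\leq L^\kappa}\ \sum_{\substack{a\bmod q\\ \gcd(a,q)=1}}\widehat\nu(a/q)\,e(am/q),\qquad|\widehat\nu(a/q)|\leq Aq^{-0.99},
\]
such that $\sum_{m\in I}(r_2(m)-\nu(m))_+\leq\eta|I|$.

2) For a given $d\geq3$, we have $\sum_{m\in I}(r_d(m)-AL^{d-2})_+\leq\eta L^{d-2}|I|$.
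\end{lemma}

\begin{lemma}\label{L:small}
Let $d\geq2$, $R\geq1$ and $\varepsilon>0$. There exists $\delta>0$ such that, if $0\leq w\leq1$ is a Borel function supported in $B_R$ with $\int w\leq\delta$, then $Z=\{y:Tw(y)>\varepsilon\}$ has finite measure. If $d=2$, then for $L\geq1$
\[
|Z\setminus B_L|\leq C\,\omega_w(L^{-0.98})^{5/2}+CL^{-c}.
\]
\end{lemma}

\begin{proof}
Let $L$ be a large power of $2$ and let $L\leq|y|<2L$. Then $\mu_{\sqrt m}*w(y)\leq C_RL^{1-d}$, and this quantity vanishes unless $|\sqrt m-|y||\leq R$. These $m$ lie in an interval of length between $L$ and $8RL$, contained in $[L^2/2,8L^2]$. We apply Lemma \ref{L:sieve} with $\eta=\varepsilon/(16RC_R)$. The positive parts appearing there contribute at most $\varepsilon/2$ to $Tw(y)$.

\emph{The case $d\geq3$.} For $y\in Z$ outside a large ball we get
\[
\varepsilon/2\leq C\sum_mm^{d/2-1}\mu_{\sqrt m}*w(y).
\]
Let $Y$ be a bounded Borel set of such points. Let $u(\lambda)=s_d\lambda^{d/2-1}\langle\mu_{\sqrt\lambda}*w,\chi_Y\rangle$, where $2s_d$ is the area of the unit sphere. This function is continuous, with compact support in $(0,+\infty)$, and
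\[
\int u(\lambda)e(k\lambda)\,d\lambda=\int_Y\int w(x)e(k|x-y|^2)\,dx\,dy .
\]
For $k=0$ this is at most $\delta|Y|$. For $k\neq0$ its modulus is at most $|2k|^{-d/2}\|w\|_2|Y|^{1/2}$, which is summable in $k$. The Poisson formula gives $\varepsilon|Y|/2\leq C\delta|Y|+C|Y|^{1/2}$. If $\delta$ is small, $|Y|$ is bounded independently of $Y$.

\emph{The case $d=2$.} Let $Y=Z\cap\{L\leq|y|<2L\}$ and $\beta=|Y|$. Then
\[
\frac{\varepsilon\beta}2\leq\sum_m\nu(m)\psi(m/L^2)\,\langle\mu_{\sqrt m}*w,\chi_Y\rangle .
\]
Let $c_0$ be the exponent in Lemma \ref{L:comb} for the parameter $1/100$, and choose $\kappa=\min(1/100,c_0/400)$ in Lemma \ref{L:sieve}. Expand $\nu$, and apply Lemma \ref{L:comb} with $K=L^{1/100}$ to each of its frequencies, of which there are at most $L^{2\kappa}$. Since $\psi(|x-y|^2/L^2)=1$ on $B_R\times Y$, we obtain
\[
\frac{\pi\varepsilon\beta}2\leq\sum_{|\tau|\leq L^{1/100}}\widehat\nu(\tau)\int w\,g_\tau\,dx+CL^{-c_0/200}\beta^{1/2}.
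\]
Here $\tau$ runs over the rationals with denominator at most $L^\kappa$. The term $\tau=0$ is at most $A\delta\beta$. We choose $\delta$ so small that it is absorbed by the left side.

The terms $\tau$ and $-\tau$ are conjugate. Split the positive $\tau$ into the $O(\log^2L)$ blocks of Lemma \ref{L:block}, with $Q$ and $K$ powers of $2$. Put
\[
W(M)^2=\int_{M\leq|\xi|\leq16M}|\widehat w(\xi)|^2d\xi .
\]
By that lemma and Plancherel's theorem, one block contributes at most
\[
CQ^{-0.27}K^{-0.04}\beta^{4/5}W(KL)+CL^{-1}\beta^{1/2}.
\]
Summing over $Q\geq\max(1,(4K)^{-1})$, and then over $K$, we get
\[
\beta\leq C\beta^{4/5}X_L+CL^{-c}\beta^{1/2},\qquad X_L=\sum_{K\geq L^{-0.01}/4}\min(K,1/K)^{0.04}\,W(KL).
\]
Hence $\beta\leq CX_L^5+CL^{-2c}$. Now sum over the powers of two $L\geq L_1$. By the Cauchy--Schwarz inequality and Lemma \ref{L:mod},
\begin{align*}
\sum_{L\geq L_1}X_L^5\leq\Big(\sum_{L\geq L_1}X_L^2\Big)^{5/2}
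&\leq C\Big(\int_{|\xi|\geq L_1^{0.99}/4}|\widehat w|^2\Big)^{5/2}\\
&\leq C\,\omega_w(4L_1^{-0.99})^{5/2}.
\end{align*}
This proves the estimate for all large $L$. The remaining values are covered by increasing $C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $R\geq1$ be such that all the $\Omega_j$ lie in $B_{R-1}$. Let $\delta$ be given by Lemma \ref{L:small} for $\varepsilon/(3J)$. We may assume $J\delta\leq\varepsilon/3$. Choose smooth functions $0\leq v_j\leq1$, supported in $B_R$, such that $w_j=|v_j-\chi_{\Omega_j}|$ has integral at most $\delta$. Then $\omega_{w_j}(t)\leq2\omega(t)+Ct^2$.

Define $\widetilde\Phi$ as in (\ref{Phi}), with $v_j$ in place of $\chi_{\Omega_j}$. Since $|\Phi-\widetilde\Phi|\leq\sum_jw_j(x+\sigma n_j)$, for $|y|>R$ we have
\[
|\mathcal D(y)|\leq\Big|\mathcal M\widetilde\Phi(y)-\iint\widetilde\Phi\Big|+J\delta+\sum_jTw_j(y).
\]
Let $\mathcal F$ be the Fourier transform in the first variable. By the Poisson formula,
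\[
\mathcal M\widetilde\Phi(y)-\iint\widetilde\Phi=\sum_{k\neq0}\int_{SO(d)}\mathcal F\widetilde\Phi(\sigma k,\sigma)\,e(y\cdot\sigma k)\,d\sigma .
\]
The $k$-th term is $O(|k|^{-d-1})$, uniformly in $y$. It is also the Fourier transform of a smooth density on a sphere, so it tends to $0$ as $|y|\to+\infty$. Hence the sum has modulus less than $\varepsilon/3$ for large $|y|$. For such $y$, the inequality $|\mathcal D(y)|>\varepsilon$ forces $Tw_j(y)>\varepsilon/(3J)$ for some $j$, and Lemma \ref{L:small} applies.
\end{proof}

\section{Proof of Theorem \ref{T1}}

List the given sets as $E_2,E_3,\ldots$, in such a way that each occurs infinitely often. Let $U$ be a nonempty open set of positions. Choose a closed ball $\Omega_1$ and a nonzero smooth function $\gamma:SO(d)\to[0,1]$ with $\Omega_1\times\operatorname{supp}\gamma\subset U$, and put $n_1=0$.

We construct disjoint compact sets $\Omega_j\subset E_j$ and vectors $n_j\in\Z^d$, for $j\geq2$, so that every function $\Phi_J$ defined by (\ref{Phi}) has positive integral. This holds for $J=1$. Assume it for some $J$. By Theorem \ref{T2}, the set where $\mathcal M\Phi_J=0$ has finite measure. Since $|E_{J+1}|=+\infty$, there is a compact set $\Omega_{J+1}\subset E_{J+1}$ of positive measure, disjoint from the previous ones, on which $\mathcal M\Phi_J>0$. Then
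\[
0<\int_{\Omega_{J+1}}\mathcal M\Phi_J(y)\,dy=\sum_{n\in\Z^d}\iint\Phi_J(x,\sigma)\,\chi_{\Omega_{J+1}}(x+\sigma n)\,dx\,d\sigma .
\]
Let $n_{J+1}$ be the index of a positive term. This completes the induction.

The sets
\[
\{(x,\sigma):\sigma\in\operatorname{supp}\gamma,\ x+\sigma n_j\in\Omega_j\text{ for }1\leq j\leq J\}
\]
are compact, nonempty, contained in $U$, and decreasing in $J$. Let $(x,\sigma)$ belong to all of them. The points $x+\sigma n_j$, $j\geq2$, are distinct, and $x+\sigma n_j\in E_j$. \qed

\section{Proof of Theorem \ref{T3}}

We may assume that $E$ is a Borel set. The function $\mathcal N_E(\cdot,\sigma)$ is almost everywhere constant exactly when $\widehat\chi_E$ vanishes on $\sigma\Z^2\setminus\{0\}$. This is a closed condition on $\sigma$. Suppose, for a contradiction, that it holds on an arc. The constant is then the positive integer $k=|E|$.

Choose a smooth function $0\leq\gamma\leq1$ supported in the arc, with $\gamma_0=\int\gamma>0$, and put
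\[
S_nv(y)=\int_{SO(2)}\gamma(\sigma)\,v(y+\sigma n)\,d\sigma,\qquad S=\sum_{n\neq0}S_n .
\]
The operator $S$ is symmetric, $0\leq Sv\leq Tv$ for $v\geq0$, and
\begin{equation}\label{tile}
\gamma_0\chi_E+S\chi_E=\gamma_0k\quad\text{almost everywhere.}
\end{equation}
Let $\mathcal E(L)=|E\setminus B_L|$.

\begin{lemma}\label{L:tail}
There exists $0<a\leq1$ such that $\mathcal E(L)\leq CL^{-a}$ for $L\geq1$.
\end{lemma}

\begin{proof}
Choose $R\geq1$ such that $\Omega=E\cap B_R$ has measure greater than $k-1/2$. Apply Theorem \ref{T2} to $\Phi(x,\sigma)=\gamma(\sigma)\chi_\Omega(x)$. By (\ref{tile}), for almost every $y\in E\setminus B_R$,
\[
\mathcal D(y)=S\chi_\Omega(y)-\gamma_0|\Omega|\leq\gamma_0(k-1)-\gamma_0|\Omega|<-\gamma_0/2 .
\]
Hence, for $L\geq R$,
\begin{equation}\label{one}
\mathcal E(L)\leq C\,\omega(L^{-0.98})^{5/2}+CL^{-c}.
\end{equation}

In the opposite direction, we claim that for $t\leq1$ and $M\geq1$
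\begin{equation}\label{two}
\omega(t)\leq C\big(tM^2+\mathcal E(M)\big).
\end{equation}
Let $|h|\leq t$. The set $(h+\Omega)\bigtriangleup\Omega$ is contained in the union of $(h+B_R)\bigtriangleup B_R$, which has measure $O(t)$, and of $((h+E)\bigtriangleup E)\cap B_R$. By (\ref{tile}), the measure of the latter set is
\[
\gamma_0^{-2}\,\|S\chi_E(\cdot-h)-S\chi_E\|_{L^2(B_R)}^2 .
\]
Write $\chi_E=f_1+f_2$, where $f_1=\chi_{E\cap B_M}$. Since $0\leq Sf_2\leq k$ almost everywhere and $S\chi_{B_{R+1}}$ is bounded,
\[
\int_{B_{R+1}}(Sf_2)^2\leq k\int f_2\,S\chi_{B_{R+1}}\leq C\,\mathcal E(M).
\]
By stationary phase \cite[Chapter VIII]{Stein}, the multiplier of $S_n$ is $O((|n||\xi|)^{-1/2})$. Therefore
\[
\|S_nv(\cdot-h)-S_nv\|_2\leq C(t/|n|)^{1/2}\|v\|_2 .
\]
There are $O(j)$ vectors with $j\leq|n|<j+1$. For them, the values of $S_nf_1$ on $B_{R+1}$ depend only on the restriction of $f_1$ to $A_j=\{y:||y|-j|\leq R+2\}$. These annuli have bounded overlap, so the Cauchy--Schwarz inequality gives
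\[
\|Sf_1(\cdot-h)-Sf_1\|_{L^2(B_R)}\leq Ct^{1/2}\sum_{j\leq M+R+2}j^{1/2}|E\cap A_j|^{1/2}\leq Ct^{1/2}M .
\]
This proves (\ref{two}).

Combine (\ref{one}) and (\ref{two}), with $t=L^{-0.98}$ and $M=L^{0.45}$. Since $\mathcal E(L)\to0$, there exist $c>0$ and $L_0>1$ such that $\mathcal E(L_0^{0.45})<1$ and
\[
\mathcal E(L)\leq\tfrac12\,\mathcal E(L^{0.45})^{12/5}+\tfrac12L^{-c}\qquad(L\geq L_0).
\]
Choose $0<a\leq\min(1,c)$ so small that $\mathcal E(L)\leq L^{-a}$ on $[L_0^{0.45},L_0]$. Since $0.45\cdot12/5>1$, this bound extends by induction to all $L\geq L_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
For a small $h\neq0$ let $A=E\setminus(h+E)$ and $B=(h+E)\setminus E$. They have the same measure $\delta$, which is positive and tends to $0$ with $h$. Subtract from (\ref{tile}) its translate by $h$. Almost everywhere on $A$ this gives $\gamma_0=S\chi_B-S\chi_A\leq T\chi_B$.

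Let $\lambda_L=\pi\sum_m\psi(m/L^2)\mu_{\sqrt m}$. Since $r_2(m)\leq C_sm^{s/2}$ for every $s>0$,
\begin{equation}\label{three}
\gamma_0\delta\leq C_s\sum_{L=1,2,4,\ldots}L^s\,\langle\lambda_L*\chi_B,\chi_A\rangle .
\end{equation}
By Lemma \ref{L:comb}, for any sets $A',B'$ of finite measure and $K\geq L^{a/16}$,
\begin{equation}\label{four}
\langle\lambda_L*\chi_{B'},\chi_{A'}\rangle\leq3K|A'||B'|+CK^{-2b}\big(|A'||B'|\big)^{1/2},
\end{equation}
where $0<b\leq1/2$ depends only on $a$.

If $L\leq\delta^{-8/a}$, take $K=\delta^{-1/2}$. The pairing in (\ref{three}) is then at most $C\delta^{1+b}$.

If $L>\delta^{-8/a}$, note that $\lambda_L$ is supported outside $B_{L/2}$. Of two points that contribute to the pairing, at least one lies outside $B_{L/4}$. By Lemma \ref{L:tail}, the parts of $A$ and $B$ outside this ball have measure at most $CL^{-a}$. So (\ref{four}), with $K=L^{a/2}$, bounds the pairing by $CL^{-a/2}$.

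With $s=ab/16$, inequality (\ref{three}) becomes $\gamma_0\delta\leq C\delta^{1+b/2}+C\delta^3$. This is false when $h$ is small.
\end{proof}

\section{Appendix}

We prove Lemma \ref{L:sieve}. Here $p$ denotes a prime, $\phi$ is Euler's function, and $c_q$ is the Ramanujan sum. We recall that $r_2/4$ is multiplicative, that $r_2(p^j)\leq4(j+1)$, and that $r_2(p)=4(1+\chi_4(p))$, where $\chi_4$ is the nonprincipal character modulo $4$. We also use the classical fact that a disc of radius $\rho$, with any centre, contains $\pi\rho^2+O(1+\rho^{2/3})$ integer points (see \cite{Hux}).

\begin{proof}[Proof of Lemma \ref{L:sieve}]
1) Let $D\geq1$ be a constant to be chosen, and let $z=L^{\kappa/(D+2)}$. Write $m_z$ for the largest divisor of $m$ composed of primes $p\leq z$.

\emph{The exceptional integers.} We have
\[
\sum_{m\in I}r_2(m)\log m_z=\sum_{p\leq z}\sum_{j\geq1}\log p\sum_{m\in I,\ p^j\mid m}r_2(m).
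\]
The congruence $n_1^2+n_2^2\equiv0\pmod{p^j}$ has at most $(j+1)p^j$ solutions. If $p^j\leq L^{1/20}$, each of these residue classes contains $\pi|I|p^{-2j}+O(L^{2/3})=O(|I|p^{-2j})$ vectors with $|n|^2\in I$. Such prime powers therefore contribute at most $C|I|\log z$, with an absolute constant $C$.

For each of the $O(z\log L)$ remaining prime powers up to $16L^2$, the inner sum is $O(|I|L^{-1/20}L^{1/100})$, by the divisor bound. Together they contribute $o(|I|)$. Hence
\[
\sum_{m\in I,\ m_z>z^D}r_2(m)\leq C|I|/D\leq\eta|I|
\]
for a suitable $D$. It remains to majorize $r_2(m)$ when $m_z\leq z^D$.

\emph{The sieve weight.} With both sums over squarefree $q\leq z$, let
\[
G=\sum_q\frac1{\phi(q)}\geq\log z,\qquad s(n)=G^{-2}\Big(\sum_q\frac{c_q(1)c_q(n)}{\phi(q)}\Big)^2 .
\]
Then $s\geq0$, and $s(n)=1$ if $n$ has no prime factor up to $z$. Expand the square, using multiplicativity and the identity $c_p^2=(p-1)+(p-2)c_p$. This gives $s=\sum_{q\leq z^2}s_qc_q$.

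The terms contributing to $s_q$ come from pairs of moduli $u_1u_3v$ and $u_2u_3v$, where $q=u_1u_2u_3$ and $v\leq z$ is squarefree. Each such term has modulus at most $G^{-2}/(\phi(q)\phi(v))$. Summing over $v$ and over the factorizations of $q$, we obtain $|s_q|\leq CG^{-1}q^{-0.995}$.

\emph{The majorant.} Let $\mathcal U$ be the set of integers $1\leq u\leq z^D$ composed of primes $p\leq z$, and define
\[
\nu(m)=2^{3(D+2)/\kappa}\sum_{u\in\mathcal U,\ u\mid m}r_2(u)\,s(m/u).
\]
If $1\leq m\leq16L^2$, then $m/m_z$ has at most $3(D+2)/\kappa$ prime factors. So, when $m_z\leq z^D$, the term $u=m_z$ shows that $\nu(m)\geq r_2(m)$.

Consider the function equal to $s(m/u)$ on the multiples of $u$ and to $0$ elsewhere. Its Fourier coefficient at a reduced fraction $a/q$ is $u^{-1}s_{q/\gcd(q,u)}$. Hence $\widehat\nu(a/q)=0$ for $q>z^{D+2}=L^\kappa$, and
\[
|\widehat\nu(a/q)|\leq\frac CG\sum_{t\mid q}(q/t)^{-0.995}\sum_{u\in\mathcal U,\ t\mid u}\frac{r_2(u)}u .
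\]
By Mertens' estimates, the inner sum is at most
\[
4\prod_{p^i\|t}\sum_{j\geq i}\frac{j+1}{p^j}\ \prod_{p\leq z}\Big(1+\frac{1+\chi_4(p)}p+O(p^{-2})\Big)\leq Ct^{-0.995}\log z .
\]
Thus $|\widehat\nu(a/q)|\leq Cq^{-0.99}$.

2) Apply 1) with a small parameter $\eta'$. Let $I$ be any bounded interval in $(-\infty,16L^2]$ of length at least $L$. Its part in $[1,+\infty)$ can be covered by an admissible interval of no greater length. So the estimate in 1) holds for the sum over the positive integers of $I$.

Put $N(m)=\sum_{|b|\leq4L}\nu(m-b^2)$. By the bound for Gauss sums, the Fourier coefficient of $N$ at $a/q$ is $O(Lq^{-1.49})$. These frequencies are $L^{-2\kappa}$-separated modulo $1$. The large sieve inequality \cite[Chapter 7]{IK} therefore gives
\[
\sum_{m\in I}N(m)^2\leq C|I|L^2\sum_qq^{-1.98}\leq C|I|L^2 .
\]
For $m\leq16L^2$,
\[
r_3(m)\leq N(m)+2+\sum_{b^2<m}\big(r_2(m-b^2)-\nu(m-b^2)\big)_+ .
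\]
Since $(x-A'L)_+\leq x^2/(A'L)$, we obtain
\[
\sum_{m\in I}(r_3(m)-A'L)_+\leq(C/A'+9\eta')L|I|\leq10\eta'L|I|
\]
for $A'$ large. Finally $r_d(m)=\sum_nr_3(m-|n|^2)$, where $n$ ranges over the vectors of $\Z^{d-3}$ with $|n|\leq4L$. There are at most $(9L)^{d-3}$ of them. Adding the corresponding estimates gives 2), with $A\geq9^{d-3}A'$ and $\eta'=9^{3-d}\eta/10$.
\end{proof}

\end{document}
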